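\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\eps{\epsilon}
\def\reals{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\M{{\cal M}}
\DeclareMathOperator{\td}{trdeg}

\title{A Regularity Lemma for Sparse Algebraic Hypergraphs,\\ with Applications to Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Semi-algebraic regularity lemmas describe dense hypergraphs. The graphs of incidence geometry are sparse, and their structure is understood only near the extremal exponent. We prove a regularity lemma which applies at {\it every} super-linear exponent.

In particular, for any $c>0$, all but $O(n^{1+c})$ of the incidences between $n$ points and $n$ lines can be divided into dense sub-configurations with {\it boundedly many degrees of freedom}. Each of them is defined over a field of bounded transcendence degree. The bound is $(1/c)^{O(1/c)}$, and we show that $2^{(1/c)^{1-o(1)}}$ is necessary. A conclusion of this kind was known for configurations with $\Omega(n^{4/3})$ incidences, by a theorem of Currier, Solymosi and Yu.

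The same holds for unit distances, and for any nondegenerate system of algebraic constraints on pairs of points in $\CC^d$. An infinitesimal version covers bar-joint frameworks in all dimensions. The bounds depend on $c$ and $d$ but not on the degrees of the constraints, and the partition depends only on the abstract graph.

As a by-product, $n$ points and $n$ lines have $O(n^{1+c}t^{1/3-c})$ incidences if no field of transcendence degree $O_c(1)$ contains more than $t$ of the points.
\end{abstract}

\section{Introduction}

\subsection{Sparse algebraic hypergraphs}

A $k$-uniform hypergraph on a finite set $P\subset\reals^d$ is {\it semi-algebraic} if its edges are selected by a Boolean combination of polynomial equations and inequalities. Dense hypergraphs of this kind are well understood. Following \cite{FGLNP,FPS}, Rubin \cite{Rubin} showed that $P$ splits into $O(1/\eps^{d+\delta})$ parts so that all but an $\eps$-fraction of the $k$-tuples of points lie in {\it homogeneous} products of parts, on which the relation is constant. One partition serves all relations of a given complexity, and the exponent involves only the dimension. Tidor and Yu \cite{TY} removed the $\delta$.

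The central graphs of incidence geometry behave differently. Point-line incidences and unit distances are defined by {\it equations} and contain no large bicliques, so their edges fall in the non-homogeneous pairs. Partition arguments bound the number of these edges \cite{ST,SST,FPSSZ} but reveal little about the configurations that have many of them. The task of describing such configurations is known as the {\it inverse problem}.

A configuration of $n$ objects with $n^{1+c}$ incidences satisfies far more equations than it has coordinates, so one expects it to be nearly rigid. This does not follow by counting, since the equations may be highly dependent. Nor can one rely on small rigid pieces: a graph with $n^{1+c}$ edges may have girth of order $1/c$.

\subsection{Rigidity theorems for incidence configurations}

By the number of {\it degrees of freedom} of a configuration we mean the local dimension, at that configuration, of the complex variety of all configurations that satisfy the same incidences. Building on Dvir, Garg, Oliveira and Solymosi \cite{DGOS}, and following Katz and Silier \cite{KS}, Currier, Solymosi and Yu obtained the next result, which we quote in its balanced form.

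\begin{theorem}[Currier, Solymosi and Yu \cite{CSY}]\label{Thm:CSY}
For any $\Delta>0$ and all large $n$, any $n$ points and $n$ lines in $\reals^2$ with at least $\Delta n^{4/3}$ incidences contain a sub-configuration with $\Omega_\Delta(n)$ points and $O_\Delta(1)$ degrees of freedom.
\end{theorem}

More recently, Solymosi and Tidor \cite{SolTid} conjectured a precise description of the configurations that attain the Szemer\'edi--Trotter bound, and reported that this conjecture has been resolved. For bar-joint frameworks the following is known.

\begin{theorem}[Raz and Solymosi \cite{RS}]\label{Thm:RS}
For any $c>1/2$ and all large $n$, any planar framework with $n$ joints, no three of them collinear, and $n^{1+c}$ bars, contains a rigid sub-framework with more than two joints.
\end{theorem}

Pach, Raz and Solymosi \cite{PRS} conjectured that $c=1/6$ suffices. All these statements concern large exponents. On the other hand, the unit distance exponent is now known to lie strictly between $1$ and $4/3$ \cite{Remarks,Sawin,OpenAI}, so the intermediate range contains examples of real interest. We are not aware of an earlier structure theorem that covers all of this range.

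\subsection{Main results}

We identify a $k$-uniform hypergraph $H$ with its edge set, so there are no isolated vertices. Its {\it shadow} $\partial H$ consists of the $(k-1)$-sets that are contained in an edge. For a graph, this is just the vertex set.

\medskip
\noindent{\bf Definition.} Let $A\geq1$ and $0<c\leq1$. We say that $H$ is {\it $(A,c)$-dense} if it is non-empty and $|H|\geq A|\partial H|^{1+c}$. It is {\it $(A,c)$-critical} if it is $(A,c)$-dense and no proper subset of it is.

\medskip
Repeatedly removing a minimal dense subset partitions any hypergraph as
\begin{equation}\label{Eq:Partition}
H=H_0\uplus H_1\uplus\cdots\uplus H_l,\qquad |H_0|\leq A|\partial H|^{1+c},
\end{equation}
where $H_1,\ldots,H_l$ are $(A,c)$-critical. This partition uses no geometry. Our results describe its parts under {\it every} placement of their vertices.

\medskip
\noindent{\bf Regularity.} For a field $F\subseteq\CC$, an {\it $F$-variety} is the complex zero set of a family of polynomials over $F$. Given points $p_v\in\CC^d$ and a set $B$ of vertices, $F(p_B)$ denotes the field generated over $F$ by the coordinates of all $p_b$ with $b\in B$.

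\begin{theorem}\label{Thm:Regularity}
For any $d\geq1$, $k\geq2$ and $0<c,\eps\leq1$ there is
$$
R=R(d,k,c,\eps)\leq\left(\frac{2}{c\eps}\right)^{O_{d,k}(1/c)}
$$
with the following property.

Let $H$ be an $(A,c)$-critical $k$-uniform hypergraph, let $F\subseteq\CC$ be a field, and assign an arbitrary point $p_v\in\CC^d$ to each vertex $v$. Then there is a set $B$ of at most $R$ vertices for which the following holds. Let $K\subseteq\CC$ be the algebraic closure of $F(p_B)$, and let $X_v$ be the smallest $K$-variety that contains $p_v$. Then all but $\eps|H|$ of the edges $\{v_1,\ldots,v_k\}$ are {\em homogeneous}: any polynomial over $F$ that vanishes at $(p_{v_1},\ldots,p_{v_k})$ vanishes on all of $X_{v_1}\times\cdots\times X_{v_k}$.
\end{theorem}

In other words, once boundedly many points are held fixed, the others can move {\it independently} within their varieties $X_v$, and almost every edge keeps all its equations. Suppose that $F$ and the points are real. Then every semi-algebraic relation over $F$ is constant, along a homogeneous edge, on a product of small neighborhoods of the points $p_{v_i}$ in $X_{v_i}\cap\reals^d$. Indeed, each polynomial in its description either vanishes there or keeps its sign. Unlike in the dense lemmas, the error is an $\eps$-fraction of the {\it edges}. The bounded quantity is the number of parameters, rather than the number of parts.

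\medskip
\noindent{\bf Rigidity.} For graphs, a mild local condition removes the error altogether. A {\it constraint system} over $F$ assigns to each edge $uv$ an $F$-variety $Z_{uv}\subseteq\CC^d\times\CC^d$, with $Z_{vu}$ its transpose. A {\it realization} is a choice of points with $(p_u,p_v)\in Z_{uv}$ for all edges. It is {\it $s$-nondegenerate} if, for every vertex $u$ and any $s$ distinct neighbors $v_1,\ldots,v_s$, the point $p_u$ is isolated in
$$
\{x\in\CC^d\mid (x,p_{v_i})\in Z_{uv_i}\text{ for all }1\leq i\leq s\}.
$$
For example, point-line incidences and planar unit distances are $2$-nondegenerate when the points and lines are distinct. Put $R(d,c):=R(d,2,c,1/8)\leq(2/c)^{O_d(1/c)}$.

\begin{theorem}\label{Thm:Rigid}
Let $G$ be an $(A,c)$-critical graph with $A\geq2s/c$, and let $(p_v)$ be an $s$-nondegenerate realization in $\CC^d$ of a constraint system over $F$. Then there is a set $B$ of at most $R(d,c)$ vertices so that all coordinates of all the points are algebraic over $F(p_B)$. Furthermore, every irreducible component through $(p_v)$ of the variety of realizations has dimension at most $dR(d,c)$.
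\end{theorem}

The constraints may differ from edge to edge, and their degrees are unrestricted. There is also a first-order statement.

\begin{theorem}\label{Thm:Infinitesimal}
Let $G$ be an $(A,c)$-critical graph with $A\geq2s/c$. Assign a vector $a_{uv}\in\CC^d$ to each ordered pair of adjacent vertices, so that $a_{uv_1},\ldots,a_{uv_s}$ span $\CC^d$ for any $s$ distinct neighbors of any vertex $u$. Consider the linear system
$$
a_{uv}\cdot x_u+a_{vu}\cdot x_v=0\qquad(uv\in G)
$$
in the unknowns $x_v\in\CC^d$. Then there is a set $B$ of at most $R(d,c)$ vertices so that any solution which vanishes on $B$ is zero. In particular, the solution space has dimension at most $dR(d,c)$.
\end{theorem}

\noindent{\bf Points and lines.} A {\it sub-configuration} is a set of incidences, together with the points and lines that appear in them.

\begin{theorem}\label{Thm:Lines}
Let $0<c<1/3$ and $R_c:=2R(2,c)$. Suppose that $n$ points and $n$ lines in $\reals^2$ have $I=\alpha n^{1+c}$ incidences, where $\alpha$ exceeds a constant that depends only on $c$. Then at least half of the incidences can be partitioned into sub-configurations, each of which meets the following criteria.
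\begin{enumerate}
\item It has $\Omega_c\left(\alpha^{3/(1-3c)}\right)$ points and $\Omega_c\left(\alpha^{3/(1-3c)}\right)$ lines, each in at least $\alpha/8$ of its incidences.
\item It has at most $R_c$ degrees of freedom, and pinning at most $R_c$ suitable points leaves it no infinitesimal motion.
\item The coordinates of its points generate a field of transcendence degree at most $R_c$ over $\QQ$.
\end{enumerate}
Hence, if no field of transcendence degree at most $R_c$ contains the coordinates of more than $t$ of the points, then $I=O_c\left(n^{1+c}t^{1/3-c}\right)$.
\end{theorem}

With $c=1/6$ we recover Theorem \ref{Thm:CSY}, with $\Omega(\Delta^6n)$ points and an {\it absolute} bound on the degrees of freedom. The last estimate is tight up to the factor $(n/t)^c$, as is shown by generic translates of an extremal grid configuration of size $\Theta_c(t)$. Finally, the dependence on $c$ in all the above theorems is close to optimal.

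\begin{theorem}\label{Thm:Lower}
For any $0<c\leq2^{-16}$ there is $q\geq c^{-1}2^{-6\sqrt{\log_2(1/c)}}$ with the following property. For every sufficiently large $A$ there is a point-line configuration in $\reals^2$ whose incidence graph is $(A,c)$-dense, and in which {\em every} $(A,c)$-dense sub-configuration has at least $2^q$ degrees of freedom and generates a field of transcendence degree at least $2^q$.
\end{theorem}

\subsection{Proof overview}

We do not partition the space in which the points lie. Instead we partition the space of their {\it differentials}, where each vertex becomes a subspace of dimension at most $d$, and each equation becomes a linear dependency. This reduces the upper bounds to the following statement, in which the ambient dimension is arbitrary.

\begin{theorem}\label{Thm:Linear}
Let $H$ be an $(A,c)$-critical $k$-uniform hypergraph, and assign to each vertex $v$ a subspace $V_v$, of dimension at most $d$, of a complex vector space. Then there is a set $B$ of at most $R(d,k,c,\eps)$ vertices so that, modulo $V_B:=\sum_{b\in B}V_b$, the sum $\sum_{v\in e}V_v$ is direct for all but $\eps|H|$ of the edges $e$.
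\end{theorem}

We encode each dependency by a vector, and split these vectors by a bounded number of ham-sandwich cuts. A subspace of bounded dimension meets very few of the cells, so criticality forces almost all the vectors onto the cutting hyperplanes. Points on the zero set are usually the main obstacle in a partition argument. Here they are the desired outcome: the cuts are made in a {\it generic projection}, so the vectors that lie on them have bounded span.

Several ingredients are borrowed. Repeated bisection is the construction of Guth and Katz \cite{GK}. Its use with bounded degree, and after a generic projection, goes back to Solymosi and Tao \cite{SolTao}; bounded-degree partitions also drive \cite{AMS,Rubin}. Related arguments find many points in a hyperplane when there are many rich lines \cite{DG,HS,Zahl}. Fixing vertices until most edges become independent is modeled on correlation rounding \cite{BRS}. That minimal dense subgraphs expand is a standard tool of extremal graph theory.

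Section \ref{Sec:Prelim} collects the tools. Section \ref{Sec:Regularity} proves the two regularity statements, and Section \ref{Sec:Rigid} derives the rigidity theorems. The lower bound is constructed in Section \ref{Sec:Lower}. Section \ref{Sec:Discuss} gives further applications and states what remains open.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Critical graphs}

Let $G$ be an $(A,c)$-critical graph with $n$ vertices. Deleting one edge destroys its density, so $|G|\leq An^{1+c}+1\leq2An^{1+c}$. For a non-empty set $S$ of vertices, at most $A(n-|S|)^{1+c}\leq An^c(n-|S|)$ edges avoid $S$. Therefore
\begin{equation}\label{Eq:Expand}
\text{at least }An^c|S|\text{ edges of }G\text{ meet }S.
\end{equation}
In particular, every vertex has degree at least $A$.

\begin{lemma}\label{Lemma:Closure}
Let $G$ be $(A,c)$-critical with $A\geq2s/c$, and let $S$ be a set of its vertices. Suppose that at most $|G|/8$ edges are marked {\em bad}, that both ends of every bad edge lie in $S$, and that each vertex of $S$ lies in fewer than $s$ edges that are not bad. Then $S=\emptyset$.
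\end{lemma}

\begin{proof}
Suppose that $S\neq\emptyset$, and let $b$ be the number of bad edges. By (\ref{Eq:Expand}), and since $s\leq cA/2$, we have
\begin{equation}\label{Eq:Bad}
b>(An^c-s)|S|\geq(1-c/2)An^c|S|.
\end{equation}
As $b\leq An^{1+c}/4$ and $1-c/2\geq1/2$, it follows that $|S|\leq n/2$. The bad edges form a proper subset of $G$ whose vertices lie in $S$. Hence $b\leq A|S|^{1+c}\leq2^{-c}An^c|S|$. This contradicts (\ref{Eq:Bad}), because $2^{-c}\leq1-c/2$ for $0\leq c\leq1$.
\end{proof}

\subsection{Differentials and loci}

Let $F\subseteq\CC$ be a field, and let $\Omega=\Omega_{\CC/F}$ be the complex vector space of K\"ahler differentials. Complex numbers $y_1,\ldots,y_m$ are algebraically independent over $F$ if and only if $dy_1,\ldots,dy_m$ are linearly independent in $\Omega$; this follows from \cite[Theorem 16.14]{Eisenbud}. Thus, for any finite $Y\subset\CC$,
\begin{equation}\label{Eq:Kahler}
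\dim_\CC{\rm span}\{dy\mid y\in Y\}=\td\left(F(Y)/F\right).
\end{equation}

Let $K\subseteq\CC$ be algebraically closed, and $p\in\CC^m$. The smallest $K$-variety $X_K(p)$ that contains $p$ is irreducible over $\CC$, and its dimension is $\td(K(p)/K)$. It is a single point exactly when $p\in K^m$.

\begin{lemma}\label{Lemma:Product}
If $\td(K(p_1,\ldots,p_k)/K)=\sum_i\td(K(p_i)/K)$, then
$$
X_K(p_1,\ldots,p_k)=X_K(p_1)\times\cdots\times X_K(p_k).
$$
\end{lemma}

\begin{proof}
The right hand side is an irreducible $K$-variety. It contains the left hand side, and has the same dimension.
\end{proof}

\subsection{Partitions with a zero set of bounded span}

We use the discrete ham-sandwich theorem \cite{Matousek}: for any $m+1$ finite multisets in $\reals^{m+1}$, some hyperplane has at most half of each multiset on each of its open sides. If one of the multisets is $\{0\}$, this hyperplane passes through the origin.

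\begin{lemma}\label{Lemma:Cut}
Let $(w_e)_{e\in E}$ be a finite family of vectors in $\reals^N$, and let $j\geq1$. There are linear functionals $f_1,\ldots,f_j$ on $\reals^N$ with the following properties.
\begin{enumerate}
\item[(i)] For each $\sigma\in\{+,-\}^j$, the signs of $f_1(w_e),\ldots,f_j(w_e)$ form $\sigma$ for at most $|E|/2^j$ indices $e$.
\item[(ii)] The vectors $w_e$ on which some $f_i$ vanishes span a space of dimension less than $2^j$.
\item[(iii)] At most $(j+1)^D$ patterns $\sigma\in\{+,-\}^j$ occur on any subspace of dimension at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f_1,\ldots,f_{i-1}$ have been chosen. They divide the indices on which none of them vanishes into $m=2^{i-1}$ sign classes. Choose a linear map $\pi:\reals^N\rightarrow\reals^{m+1}$ that sends every linearly independent $(m+1)$-tuple of the vectors $w_e$ to a basis. Such a map exists, as each of the finitely many tuples excludes only the zero set of a non-zero polynomial in the entries of $\pi$.

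Let $g\neq0$ be a linear functional on $\reals^{m+1}$ whose kernel bisects the images of all $m$ classes, and put $f_i:=g\circ\pi$. This yields (i) by induction. Since $\ker g$ contains no basis, the vectors $w_e$ in $\ker f_i$ span at most $m$ dimensions. Summing over $i$ gives (ii). Lastly, $j$ hyperplanes cut $\reals^D$ into at most $\sum_{i\leq D}\binom{j}{i}\leq(j+1)^D$ open cells, which gives (iii).
\end{proof}

\section{Proof of Theorems \ref{Thm:Linear} and \ref{Thm:Regularity}}\label{Sec:Regularity}

\noindent{\bf Proof of Theorem \ref{Thm:Linear}.} We may assume that the ambient space is $\sum_vV_v$, which has finite dimension. Put $D:=2dk^2$, and let $j$ be the least positive integer with
\begin{equation}\label{Eq:J}
(j+1)^D\,2^{-jc/2}\leq\eps/2.
\end{equation}
Then $j=O\left(\frac1c\left(D\log\frac{2D}{c}+\log\frac2\eps\right)\right)$, so $R(d,k,c,\eps):=2dk^22^j/\eps$ obeys the bound stated in Theorem \ref{Thm:Regularity}.

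We start with $B=\emptyset$ and enlarge it in rounds. Let $\overline V_v$ denote the image of $V_v$ in the quotient $Q$ of the ambient space by $V_B$. Call an edge $e$ {\it dependent} if the sum $\sum_{v\in e}\overline V_v$ is not direct. We stop once at most $\eps|H|$ edges are dependent. Progress is measured by
$$
\rho(B):=\sum_{e\in H}\sum_{v\in e}\dim\overline V_v,
$$
which lies between $0$ and $dk|H|$. None of its terms increases when $B$ grows.

\medskip
\noindent{\bf The vectors.} Suppose that the set $E$ of dependent edges has more than $\eps|H|$ elements. For each $e=\{v_1,\ldots,v_k\}\in E$, choose a non-zero vector
$$
w_e=(w_{e,1},\ldots,w_{e,k})\in Q^k,\qquad w_{e,i}\in\overline V_{v_i},\qquad w_{e,1}+\cdots+w_{e,k}=0.
$$
For $T\in\partial H$, let $W_T:=\left(\sum_{v\in T}\overline V_v\right)^k$, a subspace of $Q^k$ of real dimension at most $D$. If $T\subset e$ then $w_e\in W_T$: indeed, $k-1$ components of $w_e$ lie in $\sum_{v\in T}\overline V_v$, and the remaining one is minus their sum.

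\medskip
\noindent{\bf The cells.} Regard $Q^k$ as a real vector space, and apply Lemma \ref{Lemma:Cut}. Let $E_\sigma$ be the set of edges $e\in E$ whose vectors have the sign pattern $\sigma\in\{+,-\}^j$, and let $E_0$ consist of the remaining edges of $E$. If $T\in\partial E_\sigma$ then $\sigma$ occurs on $W_T$. Hence, by (iii),
$$
\sum_\sigma|\partial E_\sigma|\leq(j+1)^D|\partial H|.
$$
By (i) we have $|E_\sigma|\leq|H|/2^j$. In particular $E_\sigma$ is a proper subset of $H$, so criticality gives $|E_\sigma|\leq A|\partial E_\sigma|^{1+c}$. We combine these two bounds with weights $\frac{c}{1+c}$ and $\frac1{1+c}$, and sum over $\sigma$:
\begin{align*}
\sum_\sigma|E_\sigma|&\leq\left(\frac{|H|}{2^j}\right)^{\frac c{1+c}}A^{\frac1{1+c}}\sum_\sigma|\partial E_\sigma|\\
&\leq(j+1)^D\,2^{-jc/2}\,|H|^{\frac c{1+c}}\left(A|\partial H|^{1+c}\right)^{\frac1{1+c}}\leq\frac\eps2|H|.
\end{align*}
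The last step uses (\ref{Eq:J}) and the density of $H$. Therefore $|E_0|>\eps|H|/2$.

\medskip
\noindent{\bf The zero set.} By (ii), there are fewer than $2^j$ edges of $E_0$ whose vectors span all the vectors $w_e$ with $e\in E_0$. Add the vertices of these edges to $B$. Every component of a spanning vector vanishes in the new quotient, and hence so does every component of every $w_e$ with $e\in E_0$. Each such $w_e$ had a non-zero component $w_{e,i}\in\overline V_{v_i}$, so $\dim\overline V_{v_i}$ has dropped. Thus $\rho(B)$ decreases by at least $|E_0|>\eps|H|/2$.

It follows that there are at most $2dk/\eps$ rounds. Each adds fewer than $k2^j$ vertices, so $|B|\leq R(d,k,c,\eps)$ at the end. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{Thm:Regularity}.} Let $V_v\subseteq\Omega$ be spanned by the differentials of the $d$ coordinates of $p_v$, and let $B$ be given by Theorem \ref{Thm:Linear}. By (\ref{Eq:Kahler}), for any set $T$ of vertices the image of $\sum_{v\in T}V_v$ in $\Omega/V_B$ has dimension
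$$
\td(F(p_{B\cup T})/F)-\td(F(p_B)/F)=\td(K(p_T)/K).
$$
Hence, all but $\eps|H|$ of the edges $\{v_1,\ldots,v_k\}$ satisfy the hypothesis of Lemma \ref{Lemma:Product}. For such an edge, any polynomial over $F\subseteq K$ that vanishes at $(p_{v_1},\ldots,p_{v_k})$ vanishes on $X_K(p_{v_1},\ldots,p_{v_k})=X_{v_1}\times\cdots\times X_{v_k}$. $\Box$

\section{Proof of Theorems \ref{Thm:Rigid}, \ref{Thm:Infinitesimal} and \ref{Thm:Lines}}\label{Sec:Rigid}

\noindent{\bf Proof of Theorem \ref{Thm:Rigid}.} Apply Theorem \ref{Thm:Regularity} with $k=2$ and $\eps=1/8$. Mark the non-homogeneous edges as bad, and let $S:=\{v\mid p_v\notin K^d\}$. We check the remaining hypotheses of Lemma \ref{Lemma:Closure}.

Let $uv$ be an edge with $v\notin S$, so that $X_v=\{p_v\}$. If a polynomial $f$ over $F$ vanishes at $(p_u,p_v)$, then $f(\cdot,p_v)$ is a polynomial over $K$ that vanishes at $p_u$, and hence on $X_u$. So this edge is not bad.

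Next, suppose that $u$ lies in $s$ homogeneous edges $uv_1,\ldots,uv_s$. Then $X_u\times\{p_{v_i}\}\subseteq Z_{uv_i}$ for all $i$. By nondegeneracy, $p_u$ is an isolated point of the irreducible variety $X_u$. Hence $X_u=\{p_u\}$ and $u\notin S$.

Thus $S=\emptyset$, which is the first claim. In particular, every $s$-nondegenerate realization has transcendence degree at most $dR(d,c)$ over $F$.

For the second claim we may take $F$ to be generated by the finitely many coefficients of the constraints. Let $Y$ be an irreducible component through $(p_v)$ of the variety of realizations. The points that are isolated in their fiber under a morphism form a Zariski open set, by Chevalley's semicontinuity theorem. So the $s$-nondegenerate realizations form a non-empty open subset of $Y$. Since $F$ is countable, this subset contains a point that is generic in $Y$ over the algebraic closure of $F$. The transcendence degree of that point is $\dim Y$, whence $\dim Y\leq dR(d,c)$. $\Box$

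\bigskip
\noindent{\bf Proof of Theorem \ref{Thm:Infinitesimal}.} Let $\M$ be the solution space, and let $V_v\subseteq\M^*$ consist of the functionals $x\mapsto a\cdot x_v$ with $a\in\CC^d$. Apply Theorem \ref{Thm:Linear} with $\eps=1/8$. Mark an edge $uv$ as bad if $V_u+V_v$ is not direct modulo $V_B$, and let $S:=\{v\mid V_v\not\subseteq V_B\}$. Both ends of a bad edge clearly lie in $S$.

For any edge $uv$, the functional $x\mapsto a_{uv}\cdot x_u=-a_{vu}\cdot x_v$ belongs to $V_u\cap V_v$. If the edge is not bad, this functional therefore lies in $V_B$. Any $s$ such functionals at $u$ span $V_u$, so a vertex of $S$ lies in fewer than $s$ edges that are not bad. By Lemma \ref{Lemma:Closure}, $V_v\subseteq V_B$ for all $v$. That is, every coordinate of a solution is a linear function of its coordinates on $B$. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{Thm:Lines}.} After a rational change of coordinates, no line is vertical. Represent the line $y=ax+b$ by the point $(a,b)$, so that incidence is a $2$-nondegenerate constraint over $\QQ$. Apply (\ref{Eq:Partition}) to the incidence graph with $A:=\alpha/8$, which we may assume to be at least $4/c$. At most $A(2n)^{1+c}\leq I/2$ incidences are left over. Let $G$ be one of the critical parts.

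Theorem \ref{Thm:Rigid} gives the third criterion, and the bound on the degrees of freedom. An infinitesimal motion satisfies, for each incidence,
$$
(-a,1)\cdot(\dot x,\dot y)+(-x,-1)\cdot(\dot a,\dot b)=0.
$$
Distinct lines through a point have distinct slopes $a$, and distinct points on a line have distinct abscissas $x$. Hence Theorem \ref{Thm:Infinitesimal} applies with $s=2$. Replacing each line of $B$ by two of its points completes the second criterion.

For the first criterion, all degrees in $G$ are at least $A$ by (\ref{Eq:Expand}). Let $m_1\leq m_2$ be the sizes of the two sides of $G$. The Szemer\'edi--Trotter theorem \cite{ST} gives
$$
Am_2^{1+c}\leq|G|\leq C_0(m_1m_2)^{2/3}+2C_0m_2,
$$
with an absolute constant $C_0$. For $A\geq4C_0$ this yields $m_1^{2/3}\geq\frac{A}{2C_0}m_2^{1/3+c}\geq\frac{A}{2C_0}m_1^{1/3+c}$, so that $m_1\geq(A/2C_0)^{3/(1-3c)}$.

Finally, under the last hypothesis either $\alpha=O_c(1)$, or $t\geq m_1=\Omega_c(\alpha^{3/(1-3c)})$. In both cases $\alpha=O_c(t^{1/3-c})$. $\Box$

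\section{Proof of Theorem \ref{Thm:Lower}}\label{Sec:Lower}

We take a grid in $\reals^m$ with lines in many directions, chosen so that exponentially many independent polynomials are affine on all of these lines. Any pair of such polynomials then maps the configuration to the plane. We use the classical fact that the minors of a matrix are affine along directions of rank one.

\medskip
\noindent{\bf The parameters.} Let $u:=\lfloor\sqrt{\log_2(1/c)}\rfloor-2\geq2$ and $h:=2^u$. Put
$$
J:=\{0,\ldots,h-1\}^u,\qquad\Gamma:=J+J,\qquad q:=|J|=2^{u^2},\qquad m:=|\Gamma|\leq2^{u^2+u}.
$$
Then $q$ obeys the asserted bound, $q\leq m$, and
\begin{equation}\label{Eq:Param}
m(4hu+1)\leq5u\,2^{u^2+2u}<2^{(u+2)^2}\leq1/c.
\end{equation}
Fix $A\geq2m$, and let $T$ be an integer that is large in terms of $A$ and $c$.

\medskip
\noindent{\bf The polynomials.} For $x\in\reals^\Gamma$, let $M(x)$ be the matrix $(x_{a+b})_{a,b\in J}$. Let $\M$ be the real span of $1$ and all the minors of $M(x)$. It consists of polynomials of degree at most $q$, and includes all affine functions.

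We claim that $\dim\M\geq2^q$. Give the variable $x_\gamma$ the weight $\|\gamma\|^2$. In the principal minor on $S\subseteq J$, the term of a permutation $\pi$ of $S$ has weight
$$
\sum_{a\in S}\|a+\pi(a)\|^2=4\sum_{a\in S}\|a\|^2-\sum_{a\in S}\|a-\pi(a)\|^2.
$$
So this minor has the unique heaviest monomial $\prod_{a\in S}x_{2a}$. These monomials are distinct for distinct sets $S$, and hence the $2^q$ principal minors are linearly independent.

For $t\in\reals^u$, let $v(t):=(t^\gamma)_{\gamma\in\Gamma}$. The matrix $M(v(t))=(t^at^b)_{a,b\in J}$ has rank one. Therefore every member of $\M$ is affine on every line with direction $v(t)$.

\medskip
\noindent{\bf The directions.} Choose $t_1,\ldots,t_T\in\{1,\ldots,T^2\}^u$ independently and uniformly. By the Schwartz--Zippel lemma, $v(t_i)$ lies in a given proper subspace with probability at most $2hu/T^2$. If some $2m$ of these vectors fail to span $\reals^\Gamma$, then at least $m+1$ of them lie in the span of their predecessors among the $2m$, which is a proper subspace. The probability that this happens for some $2m$-tuple is at most
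$$
T^{2m}\,2^{2m}\left(2hu/T^2\right)^{m+1}=O_c(T^{-2}).
$$
Two of the points $t_i$ coincide with probability at most $T^{2-2u}$. We can therefore fix $T$ distinct vectors $v(t_i)$, any $2m$ of which span $\reals^\Gamma$. They are pairwise non-parallel, as each has the entry $1$ at $\gamma=0$. Their entries are positive integers not exceeding $T^{4hu}$.

\medskip
\noindent{\bf The configuration.} Let $N:=T^{4hu+1}$ and $P:=\{1,\ldots,N\}^\Gamma$. Let $L$ consist of the lines that meet $P$ and have one of the chosen directions. A line with direction $v$ contains a point $x\in P$ with $x-v\notin P$, and there are at most $mT^{4hu}N^{m-1}=mN^m/T$ such points. So the incidence graph has at most $(m+1)N^m$ vertices, and it has $TN^m$ edges. By (\ref{Eq:Param}) we have $N^{mc}=o(T)$, so this graph is $(A,c)$-dense.

The next lemma uses the argument from the proofs of the joints theorem \cite{KSS,Quilodran}.

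\begin{lemma}\label{Lemma:Zariski}
No non-zero polynomial of degree at most $q$ vanishes on all the points of an $(A,c)$-dense sub-configuration of $(P,L)$.
\end{lemma}

\begin{proof}
Pass to a critical sub-configuration, where all degrees are at least $A\geq2m>q$. Suppose that $f\neq0$ has degree at most $q$ and vanishes on its points, and choose such an $f$ of least degree. Then $f$ vanishes on each of its lines. The lines through each of its points have spanning directions, so $\nabla f$ vanishes at all these points. By minimality $\nabla f\equiv0$, so $f$ is a non-zero constant, which is absurd.
\end{proof}

\noindent{\bf Wrap-up.} Any $\Phi\in\M^2$ is a map $\reals^\Gamma\rightarrow\reals^2$ that is affine on each line of $L$. Require that $\Phi$ send the points of $P$ to distinct points, send the lines of $L$ to distinct non-vertical lines, and create no new incidences. These conditions are Zariski open and defined over $\QQ$, and a generic linear map meets them. They are therefore met by a map $\Phi_0$ whose $2\dim\M$ coefficients, in a rational basis of $\M$, are algebraically independent. Our configuration is the image of $(P,L)$ under $\Phi_0$.

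Let $P'\subseteq P$ be the point set of an $(A,c)$-dense sub-configuration. The linear map $\Phi\mapsto(\Phi(x))_{x\in P'}$ has rational coefficients, and it is injective by Lemma \ref{Lemma:Zariski}. Hence, varying $\Phi$ around $\Phi_0$ moves this sub-configuration in a family of dimension $2\dim\M\geq2^q$. Moreover, the coefficients of $\Phi_0$ are rational combinations of the coordinates of $\Phi_0(P')$, so these coordinates generate a field of transcendence degree at least $2^q$. $\Box$

\section{Discussion}\label{Sec:Discuss}

\noindent{\bf Frameworks and unit distances.} Consider a framework in $\reals^d$ with $n$ joints and at least $An^{1+c}$ bars, where $A\geq2s/c$. Suppose that no hyperplane through a joint contains $s$ of its neighbors. Apply Theorem \ref{Thm:Infinitesimal} to a critical subgraph, with $a_{uv}=p_u-p_v$. This yields a sub-framework with $m$ joints and at least $Am^{1+c}$ bars, for some $m>A$, whose infinitesimal motions form a space of dimension at most $dR(d,c)$. Thus, under this general position assumption, the analogue of Theorem \ref{Thm:RS} with boundedly many degrees of freedom holds for every $c>0$ and in every dimension. This does not prove the conjecture of \cite{PRS}, which asks for a rigid sub-framework.

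Planar unit distance graphs meet this assumption with $s=3$, and that of Theorem \ref{Thm:Rigid} with $s=2$. A critical part with $m$ points has $Am^{1+c}=O(m^{4/3})$ by \cite{SST}. Hence the bound $O_c(n^{1+c}t^{1/3-c})$ of Theorem \ref{Thm:Lines} holds for unit distances as well.

\medskip
\noindent{\bf Lines in high dimension.} Dvir {\it et al.} \cite{DGOS} showed that $n$ lines in $\CC^N$ span $O(n/r)$ dimensions if each meets $r$ others in distinct points. Passing to a dense sub-family makes the dimension bounded. Suppose that the lines have at least $An^{1+c}$ distinct intersection points, with $A\geq4/c$. Form a graph with one edge for each of these points, take a critical subgraph, and regard its lines as $2$-dimensional subspaces $V_v\subseteq\CC^{N+1}$. Two distinct points of a line span $V_v$, so the proof of Theorem \ref{Thm:Infinitesimal} gives $V_v\subseteq V_B$ for all $v$. Hence some $m$ of the lines have at least $Am^{1+c}$ intersection points and lie in a flat of dimension less than $2R(2,c)$.

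\medskip
\noindent{\bf What remains open.} Our theorems control the transcendental part of a configuration. They bound neither the degree of the remaining algebraic extension nor the heights of the coordinates, and a full inverse theorem would need both. In addition, Lemma \ref{Lemma:Cut} relies on the order of $\reals$. In view of Lewko's incidence bound over arbitrary fields \cite{Lewko}, it is natural to ask whether Theorem \ref{Thm:Linear} holds in positive characteristic.

\end{document}
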